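\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb}
\newcommand{\Z}{\mathbb{Z}^d}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\pf}{{\em Proof}.\/ }
\newcommand{\qed}{\hfill$\square$\medskip}
\newtheorem{lemma}{\indent\sc Lemma}
\newtheorem{theorem}{\indent\sc Theorem}

\begin{document}
\title{Enumeration of Stable-dominated Lattice Trees}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We count trees on $\Z$ whose edge weights are dominated by an $\alpha$-stable jump intensity. For $d>4\alpha$ the total weight of trees with $n$ vertices is asymptotic to $A\lambda^nn^{-5/2}$, with no small parameter. At the upper critical dimension $d=4\alpha<8$, for weights with a large tail constant, we prove that there is an additional factor $(\log n)^{3/13}$.
\end{abstract}

\section{Introduction and Preliminaries}

Let $\tau_n$ be the number of trees with $n$ vertices in $\Z$, counted up to translation. Hara and Slade \cite{HS90,HS92} proved that
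\begin{equation}\label{MF}
 \tau_n\sim A\lambda^nn^{-5/2}
\end{equation}
for the nearest-neighbour lattice when $d$ is large, and for sufficiently spread-out lattices when $d>8$. The scaling limit was found in \cite{DS}. Mean-field exponents for nearest-neighbour trees in $d\ge16$ are proved in \cite{FH}, and a recent alternative to the lace expansion is given in \cite{DMPS}. These methods need a small parameter. A continuum model in $d=2,3$ was solved in \cite{BI}.

At the upper critical dimension $d=8$ the right side of (\ref{MF}) is predicted to acquire a factor $(\log n)^{1/3}$ (see \cite{LI,PS,RL}). Logarithmic corrections have been proved for weakly self-avoiding walk \cite{BBS} and for long-range percolation \cite{H3}. To our knowledge they have not been proved for any model of lattice trees.

We solve this problem for long-range trees, where an edge $x$ has weight of order $|x|^{-d-\alpha}$ and the expected critical dimension is $4\min(\alpha,2)$. Let $\alpha>0$ and let $D$ be a symmetric probability distribution on $\Z\setminus\{0\}$. We use the following conditions.\\

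\textbf{(A.1)} $D(x)\le M|x|^{-d-\alpha}$ for some $M$ and all $x\ne0$.\\

\textbf{(A.2)} $\sum_{|x|>r}D(x)\ge ar^{-\alpha}$ for some $a>0$ and all $r\ge1$.\\

\textbf{(A.3)} $D(x)=K|x|^{-d-\alpha}(1+O(|x|^{-\varepsilon_0}))$ for some $K,\varepsilon_0>0$.\\

\noindent The last condition implies the first two. A {\it tree} is a finite connected acyclic graph with vertices in $\Z$, where any two points may be joined. Its weight is the product of $D(x-y)$ over its edges $\{x,y\}$. From now on $\tau_n$ is the total weight of the translation classes of trees with $n$ vertices. Labelling the vertices, we get
\begin{equation}\label{label}
 \tau_n=\frac1{n!}\sum_{\mathcal T}\ \sum_{\substack{x_1=0,\,x_2,\dots,x_n\\ \text{distinct}}}\ \prod_{\{i,j\}\in\mathcal T}D(x_i-x_j),
\end{equation}
where $\mathcal T$ runs over the trees on $\{1,\dots,n\}$. Put $\lambda=\limsup\tau_n^{1/n}$. Straight paths give $\lambda>0$, and $\tau_n\le n^{n-2}/n!$ gives $\lambda\le e$. We write $f\sim g$ if $f/g\to1$, and $f\approx g$ if $f/g$ lies between two positive constants.

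Above the critical dimension the two one-sided conditions suffice.

\begin{theorem}\label{T1}
If $d>4\alpha$ and (A.1), (A.2) hold, then $\tau_n\sim A\lambda^nn^{-5/2}$ for some $A\in(0,\infty)$.
\end{theorem}

The main theorem concerns the critical dimension.

\begin{theorem}\label{T2}
Let $1\le d\le7$ and $\alpha=d/4$. There is $K_0=K_0(d)$ such that if (A.3) holds with $K\ge K_0$, then for some $A\in(0,\infty)$
$$
 \tau_n\sim A\lambda^nn^{-5/2}(\log n)^{3/13}.
$$
\end{theorem}

By summation, the susceptibility then satisfies
$$
 \sum_nn^2\tau_nz^n\sim A\sqrt\pi\,(1-\lambda z)^{-1/2}|\log(1-\lambda z)|^{3/13},\qquad z\uparrow1/\lambda .
$$
Theorem \ref{T2} covers the usual spread-out weights, proportional to $\max(|x|/L,1)^{-d-\alpha}$ with $L$ large, since there $K\approx L^\alpha$. It restricts only the tail of $D$, so it also covers distributions with almost all their mass on nearest neighbours. We do not treat $K<K_0$, nor finite-range models in $d=8$.

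We also find the spatial size of a large tree. Let $\ell_n=(\sqrt{2\pi}\,n^3\tau_n\lambda^{-n})^{1/\alpha}$. Thus $\ell_n\sim cn^{1/(2\alpha)}$ in Theorem \ref{T1}, and $\ell_n\sim cn^{2/d}(\log n)^{12/(13d)}$ in Theorem \ref{T2}.

\begin{theorem}\label{T3}
Assume (A.3), $\alpha<2$, and the hypotheses of Theorem \ref{T1} or Theorem \ref{T2}. Choose a tree with $n$ vertices with probability proportional to its weight, and let $x,x'$ be independent uniform vertices of it. Then for $\zeta\in\mathbb R^d$
$$
 \lim_{n\to\infty}\E e^{i\zeta\cdot(x-x')/\ell_n}=\int_0^\infty ye^{-y^2/2-y\psi(\zeta)}dy,\qquad
 \psi(\zeta)=K\int\frac{1-\cos\zeta\cdot z}{|z|^{d+\alpha}}\,dz .
$$
\end{theorem}

The proofs are given at the end of Section \ref{App}. They share some features with the approximation scheme of Sztonyk \cite{Sz} for stable-dominated semigroups. He truncates the jump intensity and compensates its total mass, which gives a Poisson series with positive terms. He then closes an induction by playing the pointwise bound for one long jump against the mass carried by all long jumps. Conditions (A.1) and (A.2) are the lattice forms of his two size conditions. We use them in a similar way in Lemma \ref{curve}, and we reach a Poisson series in (\ref{Poisson}). In our setting it is the long edges that are cut off.

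The closest earlier work is that of Hutchcroft \cite{H1,H3} on long-range percolation. From it we take the idea of differentiating moments with respect to the cut-off, and of expanding the resulting equations to second order at the critical dimension. For trees the fugacity has to move together with the cut-off. We move it along the characteristics of Smoluchowski's equation with multiplicative kernel (see \cite{Al}). Lemma \ref{cherry} is a variant of the skeleton inequalities of \cite{AN,BFG}.

\section{Approximation}\label{App}

We call the hypotheses of Theorem \ref{T1} {\it Case I}, and those of Theorem \ref{T2} {\it Case II}. In Case II, until the end of Lemma \ref{log}, constants depend only on $d$ and on any index shown. Dependence on $D$ is then marked as $c_D$, and $K_0$ is increased finitely many times. Elsewhere constants may depend on $D$. All estimates are asserted for $t$ above a threshold which may depend on $D$ and on the index.

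Fix a smooth nonincreasing function $\phi$, equal to $1$ on $[0,1/2]$ and to $0$ on $[1,\infty)$. Let
$$
 r=e^t,\quad J_t(x)=D(x)\phi(|x|/r),\quad b_t=\sum_x(D-J_t)(x),\quad \beta_t=-\dot b_t=\sum_x\dot J_t(x),
$$
and $J_\infty=D$. A dot denotes $d/dt$, and we often omit the subscript $t$. In Case I we have $b\approx r^{-\alpha}$. Under (A.3), $b\sim b_*Kr^{-\alpha}$ and $\beta\sim\alpha b$, where $b_*=\int(1-\phi(|x|))|x|^{-d-\alpha}dx$. In both cases
\begin{equation}\label{sup}
 \beta\le Cb,\qquad \|\dot J\|_\infty+\|D-J\|_\infty\le Cbr^{-d}.
\end{equation}
We put $\vartheta=b^{-4}r^{-d}$. Then $\vartheta\approx r^{4\alpha-d}$ in Case I and $\vartheta\approx K^{-4}$ in Case II.

Choose one tree $T$ from each translation class. We write $T$ also for its vertex set, and $n=|T|$. Let $\mu=\mu_{t,h}$ give $T$ the mass $e^{hn}\prod J_t(x-y)$, the product being over edges. Set
$$
 F_k(t,h)=\mu_{t,h}(n^k),\qquad \chi_\infty(h)=F_2(\infty,h),\qquad h_c=-\log\lambda\ge-1 .
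$$

\begin{lemma}\label{cherry}
Let $g\ge0$ be a function on trees containing $0$ which is nonincreasing under inclusion, and let $f(T)=\sum_{x\in T}g(T-x)$. For $h\ge-2$, $t\le\infty$ and $k\ge1$,
$$
 \mu(fn^{k+1})\le C_kF_2^2\,\mu(fn^k).
$$
In particular $F_{k+1}\le C_kF_2^2F_k$ for $k\ge2$. If $F_2(t,h)<\infty$, then
\begin{equation}\label{open}
 F_2\big(t,h+cF_2(t,h)^{-2}\big)\le2F_2(t,h).
\end{equation}
\end{lemma}
\pf The quantity $\mu(fn^{k+1})$ is the weighted sum of $g(T)$ over trees rooted at $0$ with $k+1$ labelled marks. Let $y$ be a vertex farthest from the root among those whose descendants, including the vertex itself, carry at least two marks. Choose two of these marks.

The branch at each child of $y$ carries at most one mark. Detach at $y$ the branches carrying the two chosen marks, taking the one-point tree for a mark at $y$. We obtain two trees rooted at $y$, each with one mark. What remains is a tree $T_0\ni0$ with $k$ marks, one of which is $y$. The weight of $T$ is $e^{-2h}$ times the product of the three weights, and $g(T)\le g(T_0)$. Summation gives the first inequality.

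The proof of $\partial_hF_2=F_3\le CF_2^3$ remains valid when all sums are restricted to $n\le n_0$. Integrating, and letting $n_0\to\infty$, we get (\ref{open}). \qed

By (\ref{open}), $\chi_\infty(h)\uparrow\chi_\infty(h_c)=\infty$ as $h\uparrow h_c$. Moreover $n$ has an exponential moment whenever $F_2<\infty$, which justifies the termwise differentiations below.

For trees $T_1,T_2$ of sizes $n_1,n_2$ let
$$
 q(y)=\sum_{x_1\in T_1,\,x_2\in T_2}\dot J(x_2+y-x_1),\qquad y\in\Z .
$$
Then $\sum_yq(y)=\beta n_1n_2$ and $q\le Cbr^{-d}n_1n_2$. The sets $T_1$ and $T_2+y$ meet exactly when $y$ belongs to the difference set $T_1-T_2$.

Differentiating a weight in $t$ marks an edge, whose removal leaves two disjoint trees. We compensate by letting $h$ move so that $\dot h=-\beta F_1$. For a translation invariant function $f$ of the vertex set, of polynomial growth, we obtain
\begin{equation}\label{flow}
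 \frac d{dt}\mu(f)=\frac12\mu^{\otimes2}\sum_yq(y)\Big[f\big(T_1\cup(T_2+y)\big){\bf 1}_{y\notin T_1-T_2}-f(T_1)-f(T_2)\Big].
\end{equation}
In particular
\begin{equation}\label{mom}
 \dot F_k=\frac\beta2\sum_{i=1}^{k-1}\binom kiF_{i+1}F_{k-i+1}-I_k,
\end{equation}
where
$$
 I_k=\frac12\mu^{\otimes2}\Big[(n_1+n_2)^k\sum_{y\in T_1-T_2}q(y)\Big].
$$
Since $|T_1-T_2|\le n_1n_2$, Lemma \ref{cherry} gives
\begin{equation}\label{Ik}
 I_k\le C_kbr^{-d}F_2F_{k+2}\quad(k\ge1),\qquad I_k\le C_kbr^{-d}F_2^5F_k\quad(k\ge2).
\end{equation}

The next lemma is an induction from large scales to small ones. It sets (\ref{Ik}) against the mass $b$ of the long edges.

\begin{lemma}\label{curve}
There is $t_0$ such that for every $h\in[-2,h_c]$ the equation
$$
 h_t=h+\int_t^\infty\beta_sF_1(s,h_s)\,ds
$$
has a solution on $[t_0,\infty)$, nondecreasing in $h$, along which
\begin{equation}\label{inv}
 \frac1{F_2}=\frac1{\chi_\infty(h)}+b-\int_t^\infty\frac{I_2}{F_2^2}\,ds,\qquad
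 \int_t^\infty\frac{I_2}{F_2^2}\,ds\le C\vartheta b\le\frac b4 .
\end{equation}
\end{lemma}
\pf Let $h<h_c$. Near $h$ the functions $F_1(s,\cdot)$ are bounded and Lipschitz, uniformly in $s$. As $\beta$ is integrable, there is a unique solution for large $t$, and $F_2(t,h_t)\to\chi_\infty(h)$. By (\ref{open}), $F_1\le F_2$ and monotonicity in $t$, the solution continues backwards as long as $F_2$ stays bounded. The identity in (\ref{inv}) follows from $\dot F_2=\beta F_2^2-I_2$.

Suppose that $F_2\le2/b$ on $[t,\infty)$, as is true for large $t$. By (\ref{Ik}) the integral in (\ref{inv}) is at most $C\int_t^\infty\vartheta_sb_s\,ds\le C\vartheta_tb_t$. This is at most $b_t/4$ for $t\ge t_0$, where $t_0$ does not depend on $h$. In Case II this step uses $K\ge K_0$. Hence $F_2\le4/(3b)$ on $[t,\infty)$. By continuity the solution and the bounds extend to $t_0$.

Solutions do not cross, so they increase with $h$. Since $\dot F_1=-I_1\le0$, we have $F_1\le2/b_{t_0}$ along all of them. Letting $h\uparrow h_c$, we get the case $h=h_c$ by monotone and dominated convergence. \qed

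Unless stated otherwise, all quantities are now evaluated on the curve ending at $h_c$. Let
$$
 \chi=F_2,\qquad N=F_3/F_2,\qquad v=F_3/F_2^3,\qquad m=\beta\chi .
$$
Let $\Pp=\Pp_t$ be the probability measure $n^2\mu/\chi$, so that $\E n=N=v\chi^2$. Different trees under $\E$ are independent. We have $v\le C$, $1\le b\chi\le1+C\vartheta$, and
\begin{equation}\label{v}
 \frac{\dot\chi}\chi=m-\frac{I_2}{F_2},\qquad \frac{\dot v}v=\frac{3I_2}{F_2}-\frac{I_3}{F_3},\qquad \frac{I_2}{F_2}+\frac{I_3}{F_3}\le C\vartheta .
\end{equation}
In Case I it follows that $v$ has a limit in $(0,\infty)$. Under (A.3) we have $\alpha/2\le m\le\alpha+C\vartheta+o(1)$.

\begin{lemma}\label{moments}
We have $\E n^k\le C_kN^k$ for $k\ge1$. If (A.3) holds, $\alpha<2$, and $x,x'$ are independent uniform vertices of $T$, then $\E|x-x'|^2\le Cr^2$.
\end{lemma}
\pf In Case I the first claim follows from Lemma \ref{cherry}, since $N\approx\chi^2$. In Case II put $\bar F_k=F_k/(\chi N^{k-2})$, so that $\bar F_2=\bar F_3=1$. For $k\ge4$, (\ref{mom}) and (\ref{v}) give
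$$
 \frac d{dt}\bar F_k\le-\big((k-3)m-Ck\vartheta\big)\bar F_k+\frac m2\sum_{i=2}^{k-2}\binom ki\bar F_{i+1}\bar F_{k-i+1}.
$$
The claim follows by induction on $k$.

Let $R=\mu(\sum_{x,x'\in T}|x-x'|^2)=\chi\E|x-x'|^2$. Suppose that $T_1$ and $T_2+y$ are joined by an edge $z=x_2+y-x_1$. For $x\in T_1$, $x'\in T_2$ we write
$$
 x-(x'+y)=(x-x_1)-z+(x_2-x').
$$
When the square is summed over $x,x_1,z,x_2,x'$, the mixed terms cancel by symmetry. Dropping the indicator in (\ref{flow}), we get $\dot R\le2mR+m\chi r^2$. Thus $\bar R=R/(\chi r^2)$ satisfies $\frac d{dt}\bar R\le(m-2+C\vartheta)\bar R+m$. The coefficient of $\bar R$ is eventually below a negative constant, so $\bar R\le C$. \qed

The next four lemmas concern Case II. We need to measure how easily two trees meet. Let
$$
 X=X(T,T')=|T-T'|,\qquad \xi=\frac X{nn'}\le1,\qquad V=\E\xi,
$$
and let $W=\mu^{\otimes2}(Xnn')=V\chi^2$. Write $X_i=X(T_i,T')$, and similarly $\xi_i$. Then
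$$
 X\big(T_1\cup(T_2+y),T'\big)=X_1+X_2-\omega(y),\qquad \omega(y)=|(T_1-T')\cap(T_2+y-T')|,
$$
and $\sum_y\omega(y)=X_1X_2$. We will often use the bounds
\begin{equation}\label{two}
\begin{split}
 \sum_{y\in T_1-T_2}q(y)&\le Cbr^{-d}n_1^2n_2^2\,\xi(T_1,T_2),\\
 \sum_yq(y)\omega(y)&\le Cbr^{-d}n_1^2n_2^2n'^2\,\xi_1\xi_2 .
\end{split}
\end{equation}
Applying (\ref{flow}) in both variables gives $\dot W=2mW-U-B$, that is,
\begin{equation}\label{V}
 \frac{\dot V}V=\frac{2I_2}{F_2}-\frac{U+B}W,
\end{equation}
where
\begin{align*}
 U&=\mu^{\otimes3}\Big[(X_1+X_2)(n_1+n_2)n'\sum_{y\in T_1-T_2}q(y)\Big],\\
 B&=\mu^{\otimes3}\Big[(n_1+n_2)n'\sum_{y\notin T_1-T_2}q(y)\omega(y)\Big].
\end{align*}
We denote by $B^*\ge B$ the last expression with the sum taken over all $y$.

\begin{lemma}\label{xi}
We have $\E\xi^4\le CV^4$.
\end{lemma}
\pf Assign each $z\in T-T'$ to the lexicographically first $x\in T$ with $z\in x-T'$. This shows that $X(\cdot,T')$ has the form required in Lemma \ref{cherry}. By symmetry so does $X(T,\cdot)$. Hence, by (\ref{two}) and $\xi\le1$,
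$$
 U+B\le Cbr^{-d}\mu^{\otimes3}\big[X_1n_1n_2^2n'(n_1+n_2)(n_1+n')\big]\le Cbr^{-d}\chi^5W .
$$
Therefore $|\dot V|\le CK^{-4}V$.

Let $f$ be translation invariant and subadditive on disjoint unions, with $0<f\le n$. Put $L_j=\mu(n^{2-j}f^j)=\chi\E(f/n)^j$. We have
$$
 \frac{(f_1+f_2)^4}{(n_1+n_2)^2}-\frac{f_1^4}{n_1^2}-\frac{f_2^4}{n_2^2}\le\sum_{i=1}^3\binom4i\frac{f_1^if_2^{4-i}}{n_1^{i-1}n_2^{3-i}} .
$$
So (\ref{flow}) and H\"older's inequality give
$$
 \dot L_1\le mL_1,\qquad \dot L_4\le C\beta(L_1L_3+L_2^2)\le C\beta L_1L_4^{3/4}\chi^{1/4}.
$$
Integrating the second inequality, we obtain
\begin{equation}\label{Ros}
 \|f/n\|_{L^4(\Pp_t)}\le c_De^{-\alpha t/4}+C\int_{t_0}^te^{-\alpha(t-s)/4}\,\E_s(f/n)\,ds .
\end{equation}

Apply (\ref{Ros}) to $f=X(\cdot,T')/n'$. Then use Minkowski's inequality in $T'$, and apply (\ref{Ros}) to $f(T')=n'\E_s\xi(\cdot,T')$. If $V_{s,s'}$ is the mean of $\xi$ under $\Pp_s\otimes\Pp_{s'}$, this yields
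$$
 (\E\xi^4)^{1/4}\le c_De^{-\alpha t/4}+C\int_{t_0}^t\!\int_{t_0}^te^{-\alpha(2t-s-s')/4}\,V_{s,s'}\,ds\,ds' .
$$
For $s\le s'\le t$, the inequality for $\dot L_1$ and (\ref{v}) show that
$$
 V_{s,s'}\le e^{CK^{-4}(s'-s)}V_s\le e^{2CK^{-4}(t-s)}V_t .
$$
Also $V_t\ge c_De^{-CK^{-4}t}$. The lemma follows if $K_0$ is large. \qed

By Lemmas \ref{moments} and \ref{xi} and H\"older's inequality,
\begin{equation}\label{count}
 \E\big[\text{a product of $j\le3$ factors $\xi$ and $k$ factors $n$}\big]\le C_kV^jN^k .
\end{equation}
Here the factors may involve several trees, and each $\xi$ is evaluated at two different ones. The strength of the interaction at scale $r$ is
$$
 u=K^{-4}Vv^2\approx VN^2r^{-d},\qquad u\le CK^{-4}.
$$
From (\ref{two}) and (\ref{count}) we get $I_k\le C_ku\chi N^{k-2}$ and $U+B^*\le CuW$. Consequently
\begin{equation}\label{slow}
 \frac{\dot\chi}\chi=m+O(u),\qquad\frac{\dot N}N=2m+O(u),\qquad \frac{|\dot v|}v+\frac{|\dot V|}V+\frac{|\dot u|}u\le Cu .
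\end{equation}
It follows that $u\ge c/t$ and, by (\ref{inv}), that $b\chi=1+O(u)$. It also follows that $u$, $v$ and $V$ change by bounded factors on intervals $[t-C\log(1/u_t),t]$.

For $p\in[-\pi,\pi]^d$ let
$$
 n_p=\sum_{x\in T}e^{ip\cdot x},\qquad X_p=\sum_{z\in T-T'}e^{ip\cdot z},\qquad \beta_p=\sum_x\dot J(x)e^{ip\cdot x},
$$
and $m_p=\beta_p\chi\in[-m,m]$. Note that
\begin{equation}\label{qhat}
 \sum_yq(y)e^{ip\cdot y}=\beta_p\,n_p(T_1)\,\overline{n_p(T_2)} .
\end{equation}
We set $\gamma_k=\gamma_k(p)=\mu(|n_p|^2n^k)/(\chi N^k)$. Then $0\le\gamma_0\le1$ and $0\le\gamma_k\le C_k$. In the next two lemmas $\delta=(1+r|p|)^2u^\varepsilon$, where $\varepsilon=\varepsilon(d)>0$ is small. Both proofs work on the interval $[s,t]$ with $s=t-\frac14\log(1/u_t)$.

\begin{lemma}\label{gamma}
Let $\gamma^*=\big(1+b^{-1}\sum_xJ(x)(1-\cos p\cdot x)\big)^{-1}$. Up to errors $O(\delta)$,
$$
 \gamma_0=\gamma^*,\qquad \gamma_1=\gamma_0^2,\qquad \gamma_2=\gamma_0^2+2\gamma_0^3,\qquad \gamma_3=3\gamma_0^2+6\gamma_0^3+6\gamma_0^4 .
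$$
\end{lemma}
\pf Put $\hat G_k=\mu(|n_p|^2n^k)$. By (\ref{flow}) and (\ref{qhat}),
$$
 \frac d{dt}\hat G_k=\beta\sum_{i=1}^k\binom ki\hat G_{k-i+1}F_{i+1}+\beta_p\sum_{i=0}^k\binom ki\hat G_i\hat G_{k-i}+O(I_{k+2}).
$$
With (\ref{slow}) this gives, up to errors $O(u)$,
\begin{align*}
 \dot\gamma_0&=(m_p\gamma_0-m)\gamma_0,\\
 \dot\gamma_1&=(2m_p\gamma_0-2m)\gamma_1,\\
 \dot\gamma_2&=(2m_p\gamma_0-3m)\gamma_2+m\gamma_1+2m_p\gamma_1^2,\\
 \dot\gamma_3&=(2m_p\gamma_0-4m)\gamma_3+m\big(3\gamma_2+\gamma_2(0)\gamma_1\big)+6m_p\gamma_1\gamma_2 .
\end{align*}
Since $b\chi=1+O(u)$, the function $\gamma^*$ satisfies the first equation up to $O(u)$. The three polynomials in the statement satisfy the other equations up to $O(u)$, with $3$ in place of $\gamma_2(0)$.

Let $\Delta_k$ be the difference between $\gamma_k$ and its asserted value. Then
\begin{align*}
 \dot\Delta_0&=\big(m_p(\gamma_0+\gamma^*)-m\big)\Delta_0+O(u),\\
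 \dot\Delta_1&=(2m_p\gamma_0-2m)\Delta_1+O(u),\\
 \dot\Delta_2&=(2m_p\gamma_0-3m)\Delta_2+O(u+|\Delta_1|),\\
 \dot\Delta_3&=(2m_p\gamma_0-4m)\Delta_3+O(u+|\Delta_1|+|\Delta_2|+|\Delta_2(0)|),
\end{align*}
where $\Delta_2(0)$ is the value at $p=0$. The four coefficients are at most $m$, $0$, $-m$ and $-2m$.

At time $s$, Lemma \ref{moments} and (A.3) show that $1-\gamma_0$ and $1-\gamma^*$ are at most $C|p|^2e^{2s}=C(r|p|)^2u^{1/2}$. Since $\gamma_1(0)=1$, the Cauchy--Schwarz inequality gives $|\Delta_1|\le Cr|p|u^{1/4}$ at that time. Also $\exp\int_s^tm\le Cu^{-\alpha/4}$. Hence at time $t$
$$
 |\Delta_0|\le Cu^{-\alpha/4}\big((r|p|)^2u^{1/2}+u\big),
$$
which is $O(\delta)$ because $\alpha<2$. Throughout $[s,t]$ we have $|\Delta_1|\le C(1+r|p|)u^{1/4}$. Finally, $\Delta_2$ and $\Delta_3$ are bounded at time $s$ and are damped at rate at least $\alpha/2$. So they too are $O(\delta)$ at time $t$. \qed

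Next we prove a law of large numbers for the difference set.

\begin{lemma}\label{LLN}
We have $\E\big|(X_p-Vn_p\overline{n'_p})/(nn')\big|^2\le C\delta^2V^2$.
\end{lemma}
\pf Let $Y(T,T')=X_p-V_sn_p\overline{n'_p}$. On $[s,t]$ define
$$
 \Phi(T')=\mu\big(Y(\cdot,T')\overline{n_p}\big),\qquad Q_0=\mu(\Phi n_p),\qquad Q_1=\mu|\Phi|^2,\qquad Q_2=\mu^{\otimes2}|Y|^2 .
$$
We have $|Y|\le nn'(\xi+CV)$ and $Y(T',T)=\overline{Y(T,T')}$. For a disjoint union,
$$
 \big|Y(T_1\cup(T_2+y),T')-Y(T_1,T')-e^{ip\cdot y}Y(T_2,T')\big|\le\omega(y).
$$

Suppose that two functions $f,g$ obey the exact rule $f(T_1\cup(T_2+y))=f(T_1)+e^{ip\cdot y}f(T_2)$. If we use this rule for all $y$ and ignore the indicator, then by (\ref{qhat}) the right side of (\ref{flow}) for $f\bar g$ equals $\beta_p\,\mu(f\overline{n_p})\,\overline{\mu(g\overline{n_p})}$. Applying this to each tree variable in $Q_0,Q_1,Q_2$, we get
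\begin{align*}
 \dot Q_0&=2m_p\gamma_0Q_0+O(uV\chi^2),\\
 \dot Q_1&=2m_p\gamma_0Q_1+\beta_p|Q_0|^2+O(uV^2\chi^3),\\
 \dot Q_2&=2\beta_pQ_1+O(uV^2\chi^2).
\end{align*}

Let us justify the error terms. The integrand of each $Q_i$ is bounded by the product of the squared sizes of its trees and at most two factors $\xi+CV$. Thus $Q_0,Q_1,Q_2$ are at most of order $V\chi^2$, $V^2\chi^3$, $V^2\chi^2$. An error arises either from the values $y\in T_1-T_2$, or from replacing a factor $Y$ by $\omega$. A second factor $\omega$ is bounded by the corresponding $X_1$. By (\ref{two}), both kinds of error add one tree, a factor $Cbr^{-d}$, one factor $\xi$ and two factors $n$. By (\ref{count}) this multiplies the order by $C\chi br^{-d}VN^2\le Cu$.

The quantities $\bar Q_0=|Q_0|/(V_s\chi^2)$, $\bar Q_1=Q_1/(V_s^2\chi^3)$ and $\bar Q_2=Q_2/(V_s^2\chi^2)$ are therefore bounded, and almost everywhere
\begin{equation}\label{Q}
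\begin{gathered}
 \tfrac d{dt}\bar Q_0\le Cu,\qquad \tfrac d{dt}\bar Q_1\le m(\bar Q_0^2-\bar Q_1)+Cu,\\
 \tfrac d{dt}\bar Q_2\le2m(\bar Q_1-\bar Q_2)+Cu .
\end{gathered}
\end{equation}

To estimate $\bar Q_0$ at time $s$, let
$$
 H=\mu^{\otimes2}\sum_{z\in T-T'}\ \sum_{x\in T,\,x'\in T'}|z-x+x'|^2 .
$$
We repeat the computation made for $R$ in Lemma \ref{moments}, bounding the sum over $z$ in a union by the two separate sums. This gives $\dot H\le2(mH+mr^2W+\beta RW)\le2mH+Cr^2W$. As $\dot W/W=2m+O(u)$, we get $H\le Cr^2W$ at all large times. Hence at time $s$
$$
 |Q_0|\le|p|(HW)^{1/2}+W(1-\gamma_0^2)\le C|p|e^sW .
$$

By (\ref{Q}), $\bar Q_0\le C(1+r|p|)u^{1/4}$ on $[s,t]$. Since $m\ge\alpha/2$, the other two inequalities give $\bar Q_2\le C\delta^2$ at time $t$. It remains to note that $|V_s-V_t|\le CVu\log(1/u)$. \qed

We can now determine the logarithmic correction.

\begin{lemma}\label{log}
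In Case II we have $u\to0$ and $v\sim c_Dt^{-6/13}$, where $0<c_D<\infty$.
\end{lemma}
\pf Let $\kappa(x)=-|x|^{1-d-\alpha}\phi'(|x|)$. This function is nonnegative, smooth and compactly supported. By (A.3),
$$
 \dot J(x)=Kr^{-d-\alpha}\kappa(x/r)(1+O(u)),
$$
because $r^{-\varepsilon_0}=o(u)$. The sums $I_2,I_3,B^*$ have nonnegative terms. So in them we may replace $\dot J$ by $Kr^{-d-\alpha}\kappa(\cdot/r)$, at relative cost $O(u)$. By Poisson summation the Fourier transform $\beta_p^\circ$ of this function satisfies $|\beta^\circ_p|\le Cb(1+r|p|)^{-d-3}$. Let $dp$ be the normalized Lebesgue measure on $[-\pi,\pi]^d$, and put
$$
 \langle f\rangle=VN^2\chi\int\beta_p^\circ f(p)\,dp,\qquad \Lambda=\langle\gamma_0^5\rangle .
$$
If $f=O(\delta)$, then $\langle f\rangle=O(u^{1+\varepsilon})$.

After the replacement, Parseval's identity and (\ref{qhat}) give
\begin{align*}
 \sum_{y\in T_1-T_2}q(y)&=\int\beta^\circ_p\,X_p(T_1,T_2)\,\overline{n_p(T_1)}\,n_p(T_2)\,dp,\\
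 \sum_yq(y)\omega(y)&=\int\beta^\circ_p\,X_p(T_1,T')\,\overline{X_p(T_2,T')}\,\overline{n_p(T_1)}\,n_p(T_2)\,dp .
\end{align*}
We replace each $X_p$ by its approximation from Lemma \ref{LLN}. In $U$ we likewise replace $X_i$ by $Vn_in'$. The errors are bounded by H\"older's inequality with exponents $2,4,4$ and Lemmas \ref{moments} and \ref{xi}. Using Lemma \ref{gamma} we obtain, up to errors $O(u^{1+\varepsilon})$,
\begin{align*}
 I_2/F_2&=\langle\gamma_0\gamma_2+\gamma_1^2\rangle=\langle\gamma_0^3+3\gamma_0^4\rangle,\\
 I_3/F_3&=\langle\gamma_0\gamma_3+3\gamma_1\gamma_2\rangle=\langle3\gamma_0^3+9\gamma_0^4+12\gamma_0^5\rangle,\\
 U/W&=2I_2/F_2,\\
 B^*/W&=2\langle\gamma_0\gamma_1^2\rangle=2\Lambda .
\end{align*}
Thus (\ref{v}) and (\ref{V}) become
\begin{equation}\label{second}
\begin{split}
 \frac{\dot v}v&=-12\Lambda+O(u^{1+\varepsilon}),\\
 \frac{\dot V}V&=-\frac BW+O(u^{1+\varepsilon})=-2\Lambda+\frac{B^*-B}W+O(u^{1+\varepsilon}).
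\end{split}
\end{equation}

We have $\gamma^*(\zeta/r)\to(1+\Psi(\zeta))^{-1}$, where
$$
 \Psi(\zeta)=b_*^{-1}\int(1-\cos\zeta\cdot x)\phi(|x|)|x|^{-d-\alpha}dx .
$$
Since $d+\alpha=5\alpha$, Lemma \ref{gamma} and dominated convergence give
$$
 \Lambda=\big(\sigma+O(u^\varepsilon)+o(1)\big)u,\qquad \sigma=\frac{b_*^{-5}}{(2\pi)^d}\int\frac{\hat\kappa(\zeta)}{(1+\Psi(\zeta))^5}\,d\zeta=b_*^{-5}\,\E\kappa(Z).
$$
Here $Z$ is the L\'evy process with exponent $\Psi$, taken at an independent Gamma$(5)$ time. Its L\'evy measure has a positive density near $0$, so $Z$ has full support. Hence $\sigma=\sigma(d)>0$.

As $B\ge0$, (\ref{second}) gives $\dot u\le-\sigma u^2$ when $K_0$ and $t$ are large. So $u\approx1/t$, and $u^{1+\varepsilon}$ is integrable. Moreover
\begin{equation}\label{ratio}
 \frac d{dt}\log\frac{V^6}v=6\,\frac{B^*-B}W+O(u^{1+\varepsilon}).
\end{equation}
The first term on the right is nonnegative. Therefore $V^6\ge c_Dv$, and
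\begin{equation}\label{Vlow}
 V^{13}\ge c_DVv^2\ge c_D/t .
\end{equation}

It remains to show that $B^*-B$ is negligible. Let
$$
 G_k(z)=\mu\big(n^k\,\#\{(x,x')\in T^2:\ x-x'=z\}\big),
$$
so that $\|G_0\|_1=\chi$ and $\|G_1\|_1=\chi N$. By (\ref{flow}) and (\ref{sup}),
$$
 \dot G_1\le mG_1+2\dot J*G_0*G_1\le mG_1+C\chi Nr^{-d}.
$$
We integrate over the interval of length $\frac1{4\alpha}\log(1/u_t)$ ending at $t$. On it $N_{t'}\approx N_te^{-2\alpha(t-t')}$ and $\exp\int_{t'}^tm\approx\chi_t/\chi_{t'}$. We obtain
$$
 G_1\le G'+C\chi Nr^{-d}u^{-1/2},\qquad G'\ge0,\quad\|G'\|_1\le C\chi Nu^{1/2}.
$$
Integrating over $T'$, we have $\mu(n'\omega(y))\le\sum_{x_1\in T_1,x_2\in T_2}G_1(x_1-x_2-y)$. Hence by (\ref{count})
\begin{align*}
 B^*-B&\le Cbr^{-d}\chi N\,\mu^{\otimes2}\Big[(n_1+n_2)n_1^2n_2^2\big(u^{1/2}+r^{-d}u^{-1/2}X(T_1,T_2)\big)\Big]\\
 &\le C\chi^2N^2r^{-d}u^{1/2}\le Cu^{3/2}V^{-2}W .
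\end{align*}

By (\ref{Vlow}), $(B^*-B)/W\le c_Dt^{-3/2+2/13}$. This is integrable and is $o(u)$. So $V^6/v$ has a positive finite limit by (\ref{ratio}), and $\dot u\sim-26\sigma u^2$ by (\ref{second}). Thus $u\sim c_Dv^{13/6}$ and $u\sim1/(26\sigma t)$, which proves the lemma. \qed

We return to both cases, and constants may again depend on $D$. We have shown that
\begin{equation}\label{both}
 b\chi\to1,\qquad \dot v/v\to0,\qquad N\approx vr^{2\alpha},\qquad N^2r^{-d}\to0 .
\end{equation}
Since $\frac d{dt}(bF_1-h_t)=-bI_1$, and $bI_1\le CNr^{-d}$ by (\ref{Ik}), we also have
\begin{equation}\label{shift}
 0\le h_c+bF_1-h_t\le CNr^{-d}.
\end{equation}
Let $w_t(j)=j\,\mu(n=j)$, so that $\sum_jj^kw_t(j)=F_{k+1}$. The last lemma lets us pass from moments to a fixed number of vertices.

\begin{lemma}\label{cos}
For large $t$ and $|\theta|\le\pi$,
$$
 \sum_jw_t(j)(1-\cos j\theta)\ge c\,\frac\chi N\,\min\big(|\theta N|^2,|\theta N|^{1/3}\big).
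$$
\end{lemma}
\pf We first find $s_0$ and $C_1$ such that
\begin{equation}\label{small}
 \sum_{j\le C_1N_s}j^2w_t(j)\ge c\chi_sN_s,\qquad t\ge s\ge s_0 .
\end{equation}
Fix a small $\eta>0$ and choose $h<h_c$ with $1/\chi_\infty(h)=\eta b_s$. Let $h'_t\le h_t$ be the curve of Lemma \ref{curve} ending at $h$, and let $F'_k$ be the moments along it. By (\ref{inv}) and (\ref{both}), for large $s$,
$$
 \E_se^{-(h_s-h'_s)n}=F'_2(s)/\chi_s\ge1-2\eta .
$$
Lemma \ref{moments} and the Paley--Zygmund inequality give $\Pp_s(n\ge N_s/2)\ge c$. So for small $\eta$ we have $h_s-h'_s\le1/N_s$. Jensen's inequality and Lemma \ref{moments} then give $F'_3(s)\approx\chi_sN_s$ and $F'_4(s)\le C\chi_sN_s^2$.

By (\ref{inv}), $F'_2\le1/(\eta b_s)$. Hence $\beta F'_2$ and $br^{-d}F_2'^5$ have bounded integrals over $[s,\infty)$. By (\ref{mom}) and (\ref{Ik}), $F'_3(t)\approx\chi_sN_s$ for all $t\ge s$. The inequality $\dot F'_4\le4\beta F'_2F'_4+3\beta F_3'^2$ then gives $F'_4(t)\le C\chi_sN_s^2$. By Markov's inequality, half of $F'_3(t)$ comes from trees with $n\le C_1N_s$. As $h'_t\le h_t$, this proves (\ref{small}).

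If $C_1N_t|\theta|\le1$, we use (\ref{small}) with $s=t$. If $C_1N_s|\theta|=1$ for some $s\in[s_0,t]$, then by (\ref{small}) and (\ref{both}) the sum in the lemma is at least
$$
 c\,\frac{\chi_s}{N_s}=c\,\frac{\chi_t}{N_t}\Big(\frac{v_tN_t}{v_sN_s}\Big)^{1/2}\ge c\,\frac{\chi_t}{N_t}\Big(\frac{N_t}{N_s}\Big)^{1/3}.
$$
The remaining $\theta$ are bounded away from $0$. For them the term $j=1$ suffices, because $w_t(1)\ge e^{-1}$ and $\chi N^{-2/3}\to0$. \qed

{\em Proof of Theorems \ref{T1} and \ref{T2}.}\/ Now $n$ denotes a large integer. By (\ref{both}) we can choose $t=t(n)$ so that $\rho=n/N_t\to\infty$, slowly enough that
$$
 n^2r^{-d}\to0,\qquad \rho\,(b\chi-1)\to0,\qquad t\sim\frac{\log n}{2\alpha}.
$$

In (\ref{label}) write $D=J_t+(D-J_t)$ and expand, calling the edges {\it short} and {\it long} accordingly. The components formed by the short edges are called {\it pieces}. Let $\tilde\tau_n$ be the sum obtained by requiring the $x_i$ to be distinct only within each piece, and normalize its terms to a probability measure. Given the coloured tree and the short increments, the long increments are independent with law $(D-J_t)/b$. By (\ref{sup}), two vertices in different pieces coincide with probability at most $Cr^{-d}$. Hence
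\begin{equation}\label{free}
 1-Cn^2r^{-d}\le\tau_n/\tilde\tau_n\le1 .
\end{equation}

A labelled forest with $k$ components, of sizes $n_1,\dots,n_k$ adding up to $n$, extends to a tree in $n^{k-2}n_1\cdots n_k$ ways \cite{Mo}. Therefore
$$
 e^{nh_t}\tilde\tau_n=\sum_{k\ge1}\frac{b^{k-1}n^{k-2}}{k!}\,w_t^{*k}(n).
$$
Let $\Pi=e^{-nbF_1}\sum_{k\ge0}(nb)^kw_t^{*k}/k!$ be the compound Poisson distribution with L\'evy measure $nbw_t$. Then
\begin{equation}\label{Poisson}
 n^2\tilde\tau_n\lambda^{-n}=b^{-1}e^{n(h_c+bF_1-h_t)}\,\Pi(n),
\end{equation}
and the exponential factor tends to $1$ by (\ref{shift}).

Put $\Sigma^2=nN$. The mean of $\Pi$ is $nb\chi=n+o(\Sigma)$ and its variance is $nbF_3\sim\Sigma^2$. Its third cumulant is $nbF_4\le CnN^2=o(\Sigma^3)$. So the characteristic function of $\Pi$, centred at $n$ and evaluated at $\theta=y/\Sigma$, tends to $e^{-y^2/2}$. By Lemma \ref{cos} its modulus is at most $\exp(-c\min(y^2,|y|^{1/3}))$ for $|y|\le\pi\Sigma$. Fourier inversion and dominated convergence give
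\begin{equation}\label{LLT}
 \sup_{j\in\mathbb Z}\Big|\sqrt{2\pi}\,\Sigma\,\Pi(n-j)-e^{-j^2/(2\Sigma^2)}\Big|\to0 .
\end{equation}
From (\ref{free})--(\ref{LLT}) and $N=v\chi^2$ we conclude that
\begin{equation}\label{final}
 \tau_n\sim(2\pi v_t)^{-1/2}\lambda^nn^{-5/2}.
\end{equation}
In Case I, $v_t$ has a positive finite limit. In Case II, $v_t\sim c(\log n)^{-6/13}$ by Lemma \ref{log}. \qed

{\em Proof of Theorem \ref{T3}.}\/ We keep the notation of the last proof. By (\ref{free}) we may use the probability measure associated with $\tilde\tau_n$. By (\ref{final}), $\ell_n^\alpha\sim\sqrt\rho/b$, so $\ell_n\approx\rho^{1/(2\alpha)}r$.

Take independent trees with law $\Pp_t$. Let $n_i$ be their sizes, let $Y_i$ be the difference of two independent uniform vertices of the $i$th tree, and let $S_j=n_1+\dots+n_j$. Let $\hat L$ be the characteristic function of $(D-J_t)/b$.

Suppose that the path from $x$ to $x'$ passes through $j$ pieces. Each has an entry and an exit vertex, and together they form a component of some size $S$. A further $k$ pieces can be attached in $n^{k-1}S$ times the product of their sizes ways. As in (\ref{Poisson}), we get
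$$
 \E e^{ip\cdot(x-x')}=\sum_{j\ge1}(b\chi)^j\hat L(p)^{j-1}\,\E\Big[e^{ip\cdot(Y_1+\dots+Y_j)}\,\frac{S_j}n\,\frac{\Pi(n-S_j)}{\Pi(n)}\Big].
$$

Let $p=\zeta/\ell_n$ and $j=y\sqrt\rho$, with $y$ in a compact subset of $(0,\infty)$. The following limits are uniform in $y$. First, $(b\chi)^j\to1$. By (A.3) and $r/\ell_n\to0$, we have $\hat L(p)^{j-1}\to e^{-y\psi(\zeta)}$. By Lemma \ref{moments}, $S_j/\Sigma\to y$ in $L^2$. The $Y_i$ are symmetric, so the same lemma gives
$$
 \E|Y_1+\dots+Y_j|^2/\ell_n^2\le C\rho^{1/2-1/\alpha}\to0 .
$$
By (\ref{LLT}), the $j$th term is therefore $\rho^{-1/2}\big(ye^{-y^2/2-y\psi(\zeta)}+o(1)\big)$.

Each term is bounded in modulus by its value at $p=0$, and these values add up to $1$. Since $\int_0^\infty ye^{-y^2/2}dy=1$, the other $j$ contribute arbitrarily little when the compact set is large. The theorem follows. \qed

\end{document}
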